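\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\Sph{\mathbb{S}^{d-1}}
\def\Eq{\mathbb{S}'}
\def\HPP{\{x_d=0\}}
\def\Pm{\mathcal{P}_m}
\def\tq{\tilde q}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Optimal rates at integer frequencies]{Optimal rates at contact points with integer frequencies in the thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal rate of convergence to the blow-up profile at contact points with integer frequencies, in every dimension and on every stratum. This rate is in general not a power. Nevertheless, the profile is a Lipschitz function of the point, and each stratum is locally covered by a $C^2$ manifold.
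\end{abstract}

\maketitle

\section{Introduction}
A solution to the \textit{thin obstacle problem} in the unit ball of $\R^d$ is a function satisfying
\begin{equation}\label{TOP}
\begin{cases}
\Delta u\le 0 &\text{in $B_1$,}\\
u\ge 0 &\text{on $B_1\cap\HPP$,}\\
\Delta u=0 &\text{in $B_1\cap(\{u>0\}\cup\{x_d\neq 0\})$.}
\end{cases}
\end{equation}
We write $x=(x',x_d)$, identify $\HPP$ with $\R^{d-1}$, and take $d\ge3$. All solutions are even in $x_d$.

Athanasopoulos and Caffarelli \cite{AC} proved that $u$ is $C^{1,1/2}$ on each side of $\HPP$. By Athanasopoulos-Caffarelli-Salsa \cite{ACS}, each point of the \textit{contact set} $\Lambda(u)=\{u=0\}\cap\HPP$ has a \textit{frequency}, which is the homogeneity of the blow-ups at that point. We denote by $\Lambda_m(u)$ the set of points with frequency $m$, where $m$ is a positive integer.

For even $m$, let $\Pm$ be the space of $m$-homogeneous harmonic polynomials that are even in $x_d$. For odd $m$, let $\Pm$ be the space of functions $f(x',|x_d|)$, where $f$ is an $m$-homogeneous harmonic polynomial that is odd in $x_d$. Let $\Pm^+$ be the cone of elements of $\Pm$ that solve \eqref{TOP}. At every $q\in\Lambda_m(u)$ we have
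\begin{equation}\label{BlowUp}
u_{q,r}:=r^{-m}u(q+r\,\cdot)\to p_q\in\Pm^+\setminus\{0\}\quad\text{as $r\to0$.}
\end{equation}
This is due to Garofalo-Petrosyan \cite{GP} for even $m$, and to Figalli, Ros-Oton and Serra \cite{FRS} for odd $m$. The \textit{spine} of the profile and the \textit{strata} are
$$L_q=\{e\in\R^{d-1}:\partial_ep_q\equiv0\},\qquad \Lambda_m^j(u)=\{q\in\Lambda_m(u):\dim L_q=j\}.$$
Here $0\le j\le d-2$ if $m\ge2$, and $j=d-1$ if $m=1$.

For even $m$, Colombo-Spolaor-Velichkov \cite{CSV} obtained a logarithmic rate in \eqref{BlowUp}, and covered the strata by $C^{1,\log}$ manifolds. Savin and Yu \cite{SY} treated all integers. For even $m$ and $d\ge4$, their proof gives the rate $|\log r|^{-2/(d-3)}$. For odd $m$, they obtained the rate $r^\alpha$ with a small $\alpha>0$, and $C^{1,\alpha}$ covering manifolds. Carducci-Velichkov \cite{CV} extended the odd case to non-zero obstacles. Recently Fern\'andez-Real \cite{Fe} showed that points with frequency $3$ can lie on the free boundary.

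More is known if an exceptional set is discarded. Following the work of Figalli-Serra \cite{FiS} on the classical obstacle problem, Fern\'andez-Real and Jhaveri \cite{FJ} covered $\Lambda_2^j(u)$, and the top stratum for each even $m$, by $C^2$ manifolds outside a set of lower dimension. This set contains the \textit{anomalous} points, where no power rate holds. Franceschini-Serra \cite{FrS} obtained higher order corrections and $C^{1,1}$ covering manifolds outside a set of dimension $d-3$.

The results below have no exceptional set. The first one gives the rate on each stratum.

\begin{thm}\label{MainRate}
Let $u$ solve \eqref{TOP}, let $0\in\Lambda_m^j(u)$, and let $p=p_0$. Then
$$u(x)=p(x)+O\big(|x|^m\omega(|x|)\big)\quad\text{as $x\to0$,}$$
where $\omega$ is as follows.
\begin{enumerate}
\item[(i)] If $m$ is odd, or if $m=2$ and $j=0$, then $\omega(r)=r$.
\item[(ii)] If $m$ is even and $j=d-2$, or if $m\ge4$ is even and $d=3$, then $\omega(r)=\exp(-c|\log r|^{1/2})$, with $c>0$ depending only on $m$ and $d$.
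\item[(iii)] If $m=2$ and $1\le j\le d-3$, or if $m\ge4$ is even and $j=d-3\ge1$, then $\omega(r)=|\log r|^{-\frac{m}{d-j-2}}$.
\item[(iv)] If $m\ge4$ is even and $j\le d-4$, then $\omega(r)=|\log r|^{-\frac{2}{d-j-3}}$.
\end{enumerate}
\end{thm}

These cases exhaust all triples $(d,m,j)$, and each rate is attained.

\begin{thm}\label{MainSharp}
For each triple $(d,m,j)$ there is a solution with $0\in\Lambda_m^j(u)$ and a constant $c_0>0$ such that
$$\sup_{B_r}|u-p_0|\ge c_0\,r^m\omega(r)\quad\text{for all small $r$.}$$
In case \textup{(ii)}, the constant $c$ in $\omega$ is replaced by a larger one.

Moreover, let $m$ be even and $p\in\Pm^+\setminus\{0\}$. If $p>0$ on $\HPP\setminus\{0\}$, then every solution with $p_0=p$ satisfies $u=p+O(|x|^{m+1})$. Otherwise there is a solution with $p_0=p$ for which $u=p+O(|x|^{m+\alpha})$ fails for every $\alpha>0$.
\end{thm}

\begin{rem}
For even $m$ and $d\ge4$, the exponent $2/(d-3)$ of \cite{SY} is therefore optimal when $(m,j)=(2,1)$ and when $m\ge4$, $j=0$. Theorem \ref{MainRate} improves it on all other strata. For $d=3$, the worst rate is faster than every power of $|\log r|$ and slower than every power of $r$.
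\end{rem}

The usual route from a rate to a stratification would give only $C^{1,\omega}$ manifolds. The strata are in fact more regular.

\begin{thm}\label{MainStrat}
Let $u$ solve \eqref{TOP} and let $m\ge2$. The map $q\mapsto p_q$ is locally Lipschitz on $\Lambda_m(u)$, and the points of $\Lambda_m^0(u)$ are isolated in $\Lambda_m(u)$.

For $1\le j\le d-2$, near each of its points, $\Lambda_m^j(u)$ is contained in a $j$-dimensional manifold. This manifold is of class $C^2$ if $m$ is even, and of class $C^{2,1/m}$ if $m$ is odd.
\end{thm}

\begin{rem}
We do not determine the best constant $c$ in case (ii), and we do not know whether the regularity of the manifolds is optimal.
\end{rem}

For the rates, we write $u$ as the potential of a measure on $\HPP$, and subtract from the kernel its Taylor polynomial of degree $m$. This produces an increasing function $\eps(r)$ that controls $u_{0,r}-p$. Its derivative $\kappa(r)=r\eps'(r)$ is essentially the mass of the measure at scale $r$. For odd $m$ this mass is superlinear in $\eps$, which leads to the rate $r$. For even $m$, the ratio $\kappa/\eps$ is governed by the capacity of $\{p\le\eps\}$ in the hyperplane.

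Several ingredients have precedents. The measure is controlled through a monotone moment, as in \cite[Appendix B]{FRS} and \cite{Fe}. The quantity $\kappa$ is modeled on the constant $\kappa_p$ of \cite{SY}, and our lower bound for it refines their comparison with a Green function. Examples obtained by adjusting parameters in the data appear in \cite{FiS,Fe}. We use a degree argument, which lets us prescribe the profile.

For the stratification at even frequencies, we compare $u$ with its translates, and not with its profile. The key is Lemma \ref{Linear}, a linear estimate that loses nothing in the exponent. It gives
$$|u(\tq+x)-u(q+x)|\le C|\tq-q|\,|x|^m\quad\text{for nearby $q,\tq\in\Lambda_m(u)$.}$$
Conservation laws for translations and rotations then give the second derivatives of the manifolds.

Section 2 contains the representation formula. Sections 3 and 4 deal with the decay at odd and even frequencies, and Section 4 also contains the slowly converging solutions. In Section 5 we compare nearby points with the same even frequency. The three theorems are deduced in Section 6.

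\section{Preliminaries}
Constants depending only on $m$ and $d$ are called \textit{universal}. We write $E'=E\cap\HPP$ for a set $E$, $\Eq=(\Sph)'$, $\hat y=y/|y|$ and $N=2m+d-2$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\Sph)$. We set $u_r=u_{0,r}$ and
$$\dot u_{q,r}=r\partial_ru_{q,r}=x\cdot\nabla u_{q,r}-mu_{q,r}.$$
Our statements are local. So, except in Subsection \ref{SlowSec}, we assume that $u$ is a solution in $B_3$ with $|u|\le1$.

\subsection{Monotonicity formulas and consequences}
We call a continuous function $v$ \textit{admissible} if $v^+$ and $v^-$ are subharmonic. Such a function lies in $H^1_{loc}$ and satisfies $\Delta v^2\ge2|\nabla v|^2$ and
\begin{equation}\label{Adm}
\|v\|_{L^\infty(B_{1/2})}+\|\nabla v\|_{L^2(B_{1/2})}\le C\|v\|_{L^1(B_1)}.
\end{equation}
The difference of two solutions is admissible. So is any continuous function that vanishes on $\Lambda(u)$ and is harmonic elsewhere. By the $C^{1,1/2}$ estimate of \cite{AC}, this includes $x\cdot\nabla u-mu$ and $\partial_eu$ for $e\in\R^{d-1}$.

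The Weiss energy $W(u;r)=\int_{B_1}|\nabla u_r|^2-m\|u_r\|^2$ of a solution satisfies (see \cite{GP})
\begin{equation}\label{Weiss}
W(u;r)=\langle u_r,\dot u_r\rangle,\qquad r\partial_rW(u;r)=2\|\dot u_r\|^2.
\end{equation}
Let $\Lambda_{\ge m}(u)$ be the set of contact points with frequency at least $m$. By Almgren's formula \cite{ACS}, a point $q\in\HPP$ lies in this set if and only if $W(u(q+\cdot);r)\ge0$ for all $r$. Thus $\Lambda_{\ge m}(u)$ is relatively closed. At its points $u_{q,r}$ is bounded as $r\to0$ and converges to some $p_q\in\Pm^+$, with $p_q=0$ exactly when the frequency exceeds $m$.

For $f\in\Pm$, Green's identity gives
\begin{equation}\label{Moment}
\langle\dot u_r,f\rangle=\int_{B_1}f\Delta u_r-u_r\Delta f.
\end{equation}
If $m$ is even and $f\in\Pm^+$, the right-hand side is non-positive. With \eqref{Weiss}, this gives the Monneau formula of \cite{GP}:
\begin{equation}\label{Monneau}
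r\partial_r\|u_r-f\|^2\ge2W(u;r)\quad\text{for even $m$ and $f\in\Pm^+$.}
\end{equation}
We fix $P\in\Pm$ such that $P=|x'|^m$ on $\HPP$ if $m$ is even, and $\Delta P=|x'|^{m-1}\mathcal H^{d-1}|_{\HPP}$ if $m$ is odd.

\subsection{The representation formula}
For $y\in\R^{d-1}$ we use the following kernels.
\begin{itemize}
\item If $m$ is even, $G(x,y)=c_d|x-y|^{2-d}$ is the fundamental solution of $-\Delta$, and $\sigma=d-2$.
\item If $m$ is odd, $G(x,y)=c_d'|x_d||x-y|^{-d}$ is the Poisson kernel of the two half-spaces, and $\sigma=d-1$. In this case formulas involving $G$ are understood for $x_d\ne0$.
\end{itemize}
Let $G_i(x,y)$ be the $i$-homogeneous term in the expansion of $G(\cdot,y)$ at $0$. It is $(-\sigma-i)$-homogeneous in $y$, and $G_m(\cdot,y)\in\Pm$. Set $K=G-\sum_{i\le m}G_i$ and $\eta(r,s)=\min\{r/s,s/r\}$.

\begin{defi}
Let $M\ge0$. Let $\mu\ge0$ be a measure on $\overline{B_1'}$ such that $\nu=|y|^{-\sigma-m}\mu$ is finite. We define
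$$\kappa(r)=Mr+\int\eta(r,|y|)\,d\nu(y),\qquad\eps(r)=\int_0^r\kappa(s)\frac{ds}s.$$
With $\mu_r(E)=r^{-\sigma-m}\mu(rE)$, we also define
$$I=\int K(\cdot,y)\,d\mu,\qquad U_r=\int_{B_2}G(\cdot,y)\,d\mu_r,\qquad Q_r=\int_{B_r}G_m(\cdot,\hat y)\,d\nu\in\Pm.$$
\end{defi}

A direct integration gives $\eps(r)=\kappa(r)+2\int_{B_r}(1-|y|/r)\,d\nu$. Hence $\eps(0+)=0$ and
\begin{equation}\label{EpsKappa}
r\eps'(r)=\kappa(r)\le\eps(r),\qquad\nu(B_r)\le\eps(r)\le2\nu(B_r)+\kappa(r).
\end{equation}
Note also that $\kappa(r)$ and $\kappa(s)$ are comparable when $r$ and $s$ are.

\begin{lem}\label{Kernel}
Let $I_r=r^{-m}I(r\,\cdot)$. For $0<r\le1$ we have
$$\sup_{\overline{B_1}}|I_r+Q_r-U_r|+\mu_r(B_2)+\|U_r\|_{L^1(B_1)}\le C\kappa(r),\qquad\|Q_r\|\le C\nu(B_r).$$
This holds for either kernel, whatever the parity of $m$.
\end{lem}

\begin{proof}
By scaling, $I_r=\int K(\cdot,y)\,d\mu_r$, $Q_r=\int_{B_1}G_m(\cdot,y)\,d\mu_r$, and
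$$\int\eta(1,|y|)|y|^{-\sigma-m}\,d\mu_r\le\kappa(r).$$
This bounds $\mu_r(B_2)$, and hence $\|U_r\|_{L^1(B_1)}$. Now let $|x|\le1$. For $|y|\ge2$ we have $|K|\le C|y|^{-\sigma-m-1}$. For $|y|<2$ we have $\sum_{i<m}|G_i|\le C|y|^{-\sigma-m+1}$. For $1\le|y|<2$ we have $|G_m|\le C$. These three bounds control $I_r+Q_r-U_r$. The bound on $Q_r$ is immediate.
\end{proof}

Given a solution $u$, we take $M=1$. We let $\mu$ be the restriction to $\overline{B_1'}$ of $-\Delta u$ if $m$ is even, and of $u\,\mathcal H^{d-1}$ if $m$ is odd.

\begin{lem}\label{Rep}
Suppose $0\in\Lambda_{\ge m}(u)$ and let $p=p_0$. Then $\nu(\overline{B_1})\le C$, and for $r\le1$,
\begin{equation}\label{Mass}
\int_{B_r}(|y|/r)^N d\nu=-\langle\dot u_r,P\rangle,\qquad\nu(B_{r/2})\le C\|u_r-p\|.
\end{equation}
Moreover, for $r\le1/2$,
\begin{equation}\label{Expansion}
|u_r-p+Q_r-U_r|\le C\kappa(r)\quad\text{in $\overline{B_1}$,}
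\end{equation}
and
\begin{equation}\label{ByEps}
|u(x)-p(x)|\le C|x|^m\eps(|x|)\quad\text{in $B_{1/4}$.}
\end{equation}
The constants are universal.
\end{lem}

\begin{proof}
The identity in \eqref{Mass} is \eqref{Moment} with $f=P$. Integrating it in $dr/r$ gives
$$\frac1N\int_{B_r}\big(1-(|y|/r)^N\big)d\nu=\langle p-u_r,P\rangle.$$
This proves the inequality in \eqref{Mass}. Since $u$ is Lipschitz, $\nu(\overline{B_1})\le C$ follows.

Let $h=u-I$. For even $m$ it is harmonic in $B_1$. For odd $m$ it is harmonic in the upper half-ball with zero values on $B_1'$, so its odd reflection is harmonic in $B_1$. Lemma \ref{Kernel} gives $\|h\|_{L^1(B_1)}\le C$, and $I_r\to0$ in $L^1(B_1)$ as $r\to0$. Since $u_r\to p$, the expansion of $h$ at $0$ begins with $p$. Thus $|h-p|\le C|x|^{m+1}$ in $\overline{B_{1/2}}$, and \eqref{Expansion} follows from Lemma \ref{Kernel}.

In particular $\|u_r-p\|_{L^1(B_1)}\le C\eps(r)$. We obtain \eqref{ByEps} from \eqref{Adm} and $\eps(2r)\le2\eps(r)$.
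\end{proof}

\section{The decay at a point with odd frequency}
In this section $m$ is odd, $0\in\Lambda_{\ge m}(u)$ and $p=p_0$. We begin with a power rate. Such a rate is known from \cite{SY}. We include a short proof, because we need constants that are uniform in the point.

\begin{lem}\label{OddHolder}
There are universal $\alpha>0$ and $C$ such that $\eps(r)\le Cr^\alpha$ for $r\le1/2$.
\end{lem}

\begin{proof}
Write $W(r)=W(u;r)$, so that $0\le W\le C$ on $(0,1]$. For $r\le1/2$ let $f=p-Q_r$ and $v=u_r-f$. We have $u_r\Delta u_r=0$ and $f=0$ on $\HPP$. So \eqref{Moment} gives
$$\langle\dot u_r,f\rangle=\int_{B_1}v\Delta v=\langle v,\dot u_r\rangle+m\|v\|^2-\int_{B_1}|\nabla v|^2.$$
By \eqref{Weiss} and the compactness of the trace,
$$W(r)=2\langle v,\dot u_r\rangle+m\|v\|^2-\int_{B_1}|\nabla v|^2\le\|\dot u_r\|^2+C\|v\|_{L^1(B_1)}^2.$$
With \eqref{Expansion}, this yields $W(r)\le rW'(r)+C\kappa(r)^2$.

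By \eqref{Mass}, $\nu(B_s\setminus B_{s/2})\le C\|\dot u_s\|$. Fubini's theorem and the Cauchy-Schwarz inequality then give
\begin{equation}\label{KappaW}
\kappa(r)^2\le C\Big(r+\int_0^1\eta(r,s)\|\dot u_s\|\frac{ds}s\Big)^2\le Cr^2+C\int_0^1\eta(r,s)W'(s)\,ds.
\end{equation}
Consequently, for all $r\le1$,
$$W(r)\le rW'(r)+C\int_0^1\eta(r,s)W'(s)\,ds+Cr^2.$$
Let $\chi(r)=\max\{r,\rho\}^{-a}$, where $0<\rho<1$ and $0<a\le1/2$. Then $\int_0^1\chi(r)\eta(r,s)\frac{dr}r\le C\chi(s)$. Multiplying by $\chi(r)/r$ and integrating, we get
$$\int_0^1\chi W\frac{dr}r\le C+C\int_0^1\chi W'\,dr\le C+Ca\int_\rho^1\chi W\frac{dr}r.$$
For a small universal $a$, we absorb the last term and send $\rho\to0$. Since $W$ is monotone, $W(r)\le Cr^a$. Now \eqref{KappaW} gives $\kappa(r)\le Cr^{a/2}$, and the lemma follows.
\end{proof}

The main lemma of this section improves the exponent to $1$, and finds the next term.

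\begin{lem}\label{OddMain}
If $\|p\|\ge c_0>0$, then $\eps(r)\le Cr$ for $r\le1/2$. If also $m\ge3$, there is a polynomial $T$ of degree at most $m+1$ with bounded coefficients, such that $T=p+O(|x|^{m+1})$ in $\{x_d\ge0\}$ and
\begin{equation}\label{Second}
\int_{B_r\cap\{x_d>0\}}|u-T|\le Cr^{d+m+1+\frac1m}\quad\text{for $r\le1/2$.}
\end{equation}
The constants depend only on $m$, $d$ and $c_0$.
\end{lem}

\begin{proof}
Suppose that $\eps(r)\le Cr^\alpha$ for some $\alpha\in(0,1]$. For small $r$, the function $v=u_r-p$ satisfies $|v|\le\delta:=Cr^\alpha$ in $B_{1/2}$. Let $g=-\partial_dp(\cdot,0+)$, a non-negative polynomial of degree $m-1$. We have
$$\Delta v^2\ge2v\Delta v=4u_rg\,\mathcal H^{d-1}|_{\HPP}.$$
Testing with a cut-off gives $\int_{B_{1/4}'}u_rg\le C\delta^2$.

For $m\ge3$, the Remez inequality \cite{BG} gives $\mathcal H^{d-1}(B'_{1/4}\cap\{g\le\tau\})\le C\tau^{1/(m-1)}$. Also $0\le u_r\le\delta$ on $B_{1/4}'$. With $\tau=\delta^{1-1/m}$ we obtain
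$$\mu_r(B_{1/4})=\int_{B_{1/4}'}u_r\le C\delta\tau^{\frac1{m-1}}+C\delta^2/\tau\le C\delta^{1+\frac1m}.$$
For $m=1$ the same bound holds, since $g$ is a positive constant. Summing over dyadic annuli gives
$$\nu(B_r)\le Cr^{\alpha'},\qquad\alpha'=\alpha(1+1/m).$$
If $\alpha'\neq1$, the definition of $\eps$ then yields $\eps(r)\le Cr^{\min\{1,\alpha'\}}$.

We start from Lemma \ref{OddHolder}, decreasing $\alpha$ slightly so that the value $\alpha'=1$ never occurs. After finitely many steps we reach $\eps(r)\le Cr$. One more step gives $\nu(B_r)\le Cr^{1+1/m}$.

Now let $m\ge3$. The measure $|y|^{-1}\nu$ is finite, with mass at most $Cr^{1/m}$ in $B_r$. Lemma \ref{Kernel}, with $m+1$ in place of $m$ and the same kernel, gives
$$\Big\|I-\int G_{m+1}(\cdot,y)\,d\mu\Big\|_{L^1(B_r)}\le Cr^{d+m+1+\frac1m}.$$
On the upper half-space, we take $T$ to be the sum of $\int G_{m+1}\,d\mu$ and the Taylor polynomial of degree $m+1$ of $h=u-I$.
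\end{proof}

\section{The decay at a point with even frequency}
In this section $m$ is even. For $z\in\Eq$, the function $NG_m(\cdot,z)$ is the zonal harmonic of degree $m$ with pole $z$. Hence
\begin{equation}\label{Zonal}
\langle Q_r,f\rangle=\frac1N\int_{B_r}f(\hat y)\,d\nu\quad\text{for $f\in\Pm$,}\qquad\|Q_r\|\ge c\,\nu(B_r),
\end{equation}
where the inequality follows by taking $f=P$. For small $\rho$ we set
$$\Psi_2(\rho)=|\log\rho|^{-1},\qquad\Psi_k(\rho)=\rho^{k-2}\quad\text{for $k\ge3$.}$$

\subsection{A lower bound for $\kappa$}

\begin{lem}\label{EvenMain}
Suppose $0\in\Lambda_m^j(u)$ and let $p=p_0$. There are a universal $c>0$, and $c_p>0$ depending on $p$, such that for each small $r$ one of the following holds, with $\kappa=\kappa(r)$ and $\eps=\eps(r)$:
\begin{enumerate}
\item[a)] $\kappa\ge c\eps$;
\item[b)] $j\ge1$ and $\kappa\ge c\eps\,\Psi_{d-j}(c_p\eps^{1/m})$;
\item[c)] $m\ge4$, $j\le d-3$ and $\kappa\ge c\eps\,\Psi_{d-j-1}(c_p\eps^{1/2})$.
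\end{enumerate}
If $p>0$ on $\Eq$, then $\eps(r)=O(r)$.
\end{lem}

\begin{proof}
The solution vanishes on $\supp\nu$. So \eqref{ByEps} gives
\begin{equation}\label{Support}
p(\hat y)\le C\eps(r)\quad\text{for $y\in B_r\cap\supp\nu\setminus\{0\}$.}
\end{equation}
If $p>0$ on $\Eq$, then $\nu$ vanishes near $0$, and $\eps(r)$ is a constant multiple of $r$ for small $r$.

Assume now that $p$ has zeros on $\Eq$, and that $\kappa\le\theta\eps$ for a small universal $\theta$. By \eqref{EpsKappa} and \eqref{Zonal}, both $\nu(B_r)$ and $\|Q_r\|$ are comparable to $\eps$. Taking $f=Q_r$ in \eqref{Zonal}, we find $y\in B_r\cap\supp\nu\setminus\{0\}$ with $Q_r(\hat y)\ge c\eps$. By \eqref{Support}, the distance from $\hat y$ to the zeros of $p$ on $\Eq$ tends to $0$ with $r$. Also $|\nabla Q_r|\le C\eps$ in $B_2$. Thus, for small $r$, there is $z\in\Eq$ with
$$p(z)=0\quad\text{and}\quad Q_r\ge c_1\eps\ \text{ in $B_{c_2}(z/2)$,}$$
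where $c_1$ and $c_2<1/2$ are universal.

The polynomial $p$ vanishes on $\Pi=L_0+\R z$. Let $k=d-\dim\Pi\ge2$, and define
$$F=\{z/2+a+b:\ a\in\Pi,\ |a|\le c_2/2,\ b\in\R^{d-1}\cap\Pi^\perp,\ |b|\le\rho\}.$$
If $z\in L_0$, then $j\ge1$, $k=d-j$, and $p\le C_p\rho^m$ on $F$. In this case we take $\rho=c_p\eps^{1/m}$. If $z\notin L_0$, then $k=d-j-1$, and $p\le C_p\rho^2$ on $F$ because $p\ge0$ on $\HPP$. In this case we take $\rho=c_p\eps^{1/2}$. The second case forces $j\le d-3$. It also forces $m\ge4$, since a non-negative quadratic form vanishes only on its kernel.

In both cases $p\le c_1\eps/2$ on $F$ if $c_p$ is small. Since $u_r\ge0$ on $F$, \eqref{Expansion} gives
$$U_r\ge Q_r-p-C\kappa\ge c_1\eps/4\quad\text{on $F$.}$$
We average this over $F$. For $y\in B_2'$, let $b_0$ be the projection of $y$ onto $\Pi^\perp$. The integral of $G(\cdot,y)$ in the variable $a$ is at most $C|b-b_0|^{2-k}$ if $k\ge3$, and at most $C(1+|\log|b-b_0||)$ if $k=2$. As $b$ ranges over a ball of radius $\rho$ in $\R^{k-1}$, the average of $G(\cdot,y)$ over $F$ is at most $C/\Psi_k(\rho)$. Therefore
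$$c_1\eps/4\le C\mu_r(B_2)/\Psi_k(\rho)\le C\kappa/\Psi_k(\rho),$$
which is b) or c).
\end{proof}

\subsection{Solutions with slow convergence}\label{SlowSec}
We use the following classical facts about the Newtonian capacity of a compact set $F$, see \cite{La}.
\begin{itemize}
\item $\capa(F)$ is the least Dirichlet energy of a function in $\dot H^1(\R^d)$ that is at least $1$ on $F$. It is also the largest mass of a measure on $F$ whose potential is at most $1$ on its support.
\item Capacity is continuous along decreasing sequences of compact sets.
\item Sets of finite $\mathcal H^{d-2}$ measure have zero capacity. This applies to bounded parts of $\{p=0\}'$ for $p\in\Pm\setminus\{0\}$.
\item Inside $\overline{B_1}$, the $\rho$-neighborhood of a subspace of codimension $k\ge2$ has capacity at most $C\Psi_k(\rho)$.
\end{itemize}
For $p\in\Pm^+\setminus\{0\}$, define
$$\gamma_p(s)=\capa\big(\{p\le s,\ 1/2\le|x|\le1\}'\big).$$
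Then $\gamma_p(s)\to0$ as $s\to0$.

\begin{lem}\label{Slow}
Suppose that $p\in\Pm^+\setminus\{0\}$ has a zero on $\Eq$. There is a solution to \eqref{TOP} with $p_0=p$ such that $E(r)=r^{-m}\sup_{B_r}|u-p|$ satisfies $r^{-\alpha}E(r)\to\infty$ as $r\to0$, for every $\alpha>0$. In addition, for small $r$ and $s$:
\begin{enumerate}
\item[a)] if $\gamma_p(s)\le Cs^\beta$ with $0<\beta\le d-2$, then $E(r)\ge c|\log r|^{-1/\beta}$;
\item[b)] if $\gamma_p(s)\le C/|\log s|$, then $E(r)\ge\exp(-C|\log r|^{1/2})$.
\end{enumerate}
Here the constants may depend on $p$ and $u$.
\end{lem}

\begin{proof}
\textit{Step 1: A family of solutions.}
Let $\mathcal X$ be the space of harmonic polynomials of degree less than $m$ that are even in $x_d$. Let $\mathcal Y$ be the orthogonal complement of $P$ in $\Pm$. For a constant $R\ge1$ fixed below and a small $\delta>0$, set
$$\mathcal D=\{(\phi,\xi)\in\mathcal X\times\mathcal Y:\ \|\phi\|\le\delta,\ \|\xi\|\le R\delta\}.$$
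For $(\phi,\xi)\in\mathcal D$, define
$$p^\xi=p+\xi-\big(\min_{\Eq}(p+\xi)\big)P,\qquad f=p^\xi-\delta P+\phi.$$
Then $p^\xi\in\Pm^+$ has a zero on $\Eq$, and $\|p^\xi-p\|\le CR\delta$.

Let $w$ minimize the Dirichlet energy in $\dot H^1(\R^d)$ subject to $w\ge-f$ on $\overline{B_1'}$, and let $u=f+w$. This function solves \eqref{TOP}, and it depends continuously on $(\phi,\xi)$ in $H^1(B_1)$. We have $w=\int G(\cdot,y)\,d\mu$ for a finite measure $\mu\ge0$ on $\overline{B_1'}$, and $u=0$ holds $\mu$-almost everywhere. By lower semicontinuity, $u\le0$ on $\supp\mu$.

On $\overline{B_1'}$ we have $-f\le C\delta$ and $\{f\le0\}\subset\{p\le CR\delta\}$. We compare $w$ with $C\delta$ times the capacitary potential of the last set. This gives, uniformly on $\mathcal D$ and for fixed $R$,
\begin{equation}\label{SmallW}
\|w\|_{H^1(B_1)}=o(\delta)\quad\text{as $\delta\to0$.}
\end{equation}
Hence $\|u-p^\xi\|\le C_0\delta$ for small $\delta$, with $C_0\ge1$ independent of $R$. We fix $R=2C_0$.

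\textit{Step 2: The choice of parameters.}
Let $\pi_{\mathcal X}$ and $\pi_{\mathcal Y}$ be the orthogonal projections in $L^2(\Sph)$. For $\rho\in(0,1]$, define
$$\Phi_\rho(\phi,\xi)=\big(\pi_{\mathcal X}u_\rho,\ \pi_{\mathcal Y}(u_\rho-p)\big).$$
By \eqref{SmallW}, $\Phi_1=\mathrm{id}+o(\delta)$. So $\Phi_1$ has degree $1$ on $\mathcal D$ with respect to $0$.

Suppose $\Phi_\rho(\phi,\xi)=0$. Then the trace of $u_\rho$ contains only spherical harmonics of degree at least $m$. Comparing with its harmonic extension gives $W(u;\rho)\ge0$. Thus $W(u;\cdot)\ge0$ on $[\rho,1]$. Adding an element of $\Pm$ does not change $W$, so
$$0\le W(u;1)=W(\phi+w;1)\le-\|\phi\|^2+o(\delta^2).$$
Hence $\|\phi\|<\delta$. By \eqref{Monneau}, we also have
$$\|\xi\|=\|\pi_{\mathcal Y}(u_\rho-p^\xi)\|\le\|u-p^\xi\|\le C_0\delta<R\delta.$$
Therefore no $\Phi_\rho$ vanishes on $\partial\mathcal D$. By homotopy invariance of the degree, each $\Phi_\rho$ has a zero in $\mathcal D$.

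Take $\rho_n\to0$ such that the corresponding zeros converge. Let $u^n$ be the associated solutions. From now on $(\phi,\xi)$ denotes the limit, and $u$ is its solution. Then $W(u;r)\ge0$ for all $r$, so $u_r\to p^*\in\Pm^+$. For fixed $r$, \eqref{Monneau} gives
$$\limsup_n\|u^n_{\rho_n}-p^*\|\le\|u_r-p^*\|.$$
Sending $r\to0$ yields $\pi_{\mathcal Y}(p^*-p)=0$. Since $p$ has a zero on $\Eq$, we conclude that
$$p^*=p+\tau P\quad\text{with $\tau\ge0$.}$$
By \eqref{Monneau} again, $\|p^*-p^\xi\|\le C_0\delta$.

\textit{Step 3: An upper bound for $\kappa$.}
The measure $\nu=|y|^{-\sigma-m}\mu$ is finite, by Lemma \ref{Rep} applied to a rescaling of $u$. The function $u-I=f+\sum_{i\le m}\int G_i\,d\mu$ is a polynomial of degree at most $m$. Since $I_r\to0$ in $L^1(B_1)$, it equals $p^*$. Thus $u=p^*+I$, and \eqref{Expansion} holds with $p^*$ for all $r\le1$ and \textit{with $M=0$}. We use this value of $M$ below.

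The terms of degree $m$ give $\int G_m\,d\mu=p^*-p^\xi+\delta P$. Pairing with $P$ shows that $\nu(\overline{B_1})\le C\delta$. Also $\nu\ne0$, since $p^\xi-\delta P$ is negative somewhere on $\Eq$. Hence $0<\eps(r)\le C\delta$ on $(0,1]$.

On $A=\supp\mu_s\cap\{1/2\le|y|\le1\}$ we have $u_s\le0$. So \eqref{Expansion} gives
$$p+U_s\le p^*+U_s\le C\eps(s)\quad\text{on $A$.}$$
Both $p$ and $U_s$ are non-negative there. Thus $A\subset\{p\le C\eps(s)\}$, and $\mu_s(A)\le C\eps(s)\gamma_p(C\eps(s))$. Summing over $s\in\{1,\frac12,\frac14,\dots\}$, we get
\begin{equation}\label{KappaUp}
\kappa(r)\le C\sum_s\eta(r,s)\,\eps(s)\,\gamma_p(C\eps(s))\quad\text{for $r\le1$.}
\end{equation}

Suppose that
\begin{equation}\label{Growth}
\eps(s)\le(s/r)^{1/d}\eps(r)\quad\text{for all $s\in[r,1]$.}
\end{equation}
Since $\eps$ is increasing, \eqref{KappaUp} gives
\begin{equation}\label{Ratio}
\frac{\kappa(r)}{\eps(r)}\le C\sum_s\eta(r,s)^{1-1/d}\gamma_p(C\eps(s))\le C\gamma_p(C\delta)\le\frac1{2d}
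\end{equation}
if $\delta$ is small. Condition \eqref{Growth} is trivial for $r=1$, and it holds whenever $\kappa\le\eps/d$ on $[r,1]$. By continuity, \eqref{Growth} and \eqref{Ratio} hold for all $r\in(0,1]$.

\textit{Step 4: Conclusion.}
If $\tau>0$, then $\nu$ vanishes near $0$, as in \eqref{Support}. Then $\kappa=\eps$ for small $r$, contradicting \eqref{Ratio}. Hence $p^*=p$.

The first inequality in \eqref{Ratio} shows that $\kappa/\eps\to0$ as $r\to0$. Therefore $r^{-\alpha}\eps(r)\to\infty$ for each $\alpha>0$. By \eqref{Expansion}, \eqref{Zonal} and \eqref{EpsKappa},
$$E(r)\ge c\|u_r-p\|_{L^1(B_1)}\ge c\,\nu(B_r)-C\kappa(r)\ge c\,\eps(r)\quad\text{for small $r$.}$$

Let $g(t)=t^{1+\beta}$ in case a), and $g(t)=t/|\log t|$ in case b). This function is increasing, and $g(\lambda t)\le\lambda^{d-1}g(t)$ whenever $\lambda\ge1$ and $\lambda t\le1/e$. Thus \eqref{KappaUp} and \eqref{Growth} give
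$$r\eps'(r)\le C\sum_s\eta(r,s)^{1/d}g(\eps(r))\le Cg(\eps(r)).$$
Integrating this inequality proves a) and b).
\end{proof}

\section{Comparing points with even frequency}
In this section $m$ is even.

\subsection{A linear estimate}
The next lemma applies to admissible functions that are harmonic outside a cone of small capacity.

\begin{lem}\label{Linear}
For each integer $\ell\ge1$ there are $\delta,C>0$, depending only on $\ell$ and $d$, with the following property. Let $\psi\in C^\infty(\Sph)$ satisfy $\|\psi\|_{H^1(\Sph)}\le\delta$. Let $v$ be admissible in $B_1$, and harmonic near every $x\ne0$ with $\hat x\in\supp(1-\psi)$. If $v=O(|x|^\ell)$ as $x\to0$, then
$$|v(x)|\le C\|v\|_{L^\infty(B_1)}|x|^\ell\quad\text{in $B_1$.}$$
\end{lem}

\begin{proof}
Assume $|v|\le1$. Let $V(t,\theta)=e^{\ell t}v(e^{-t}\theta)$, $n=2\ell+d-2$ and $\lambda_i=i(i+d-2)$. In these variables the Laplacian corresponds to
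$$\mathcal L=\partial_t^2-n\partial_t+\Delta_{\Sph}+\lambda_\ell.$$
Let $V_<$ and $V_\ell$ be the components of $V$ along the spherical harmonics of degree less than $\ell$ and equal to $\ell$. Define
$$H(t)=\|V\|^2,\qquad D(t)=\|V_t\|^2+\|V-V_\ell\|_{H^1(\Sph)}^2.$$
By assumption and \eqref{Adm}, $H(t)$ and $\int_t^{t+1}D$ are bounded as $t\to\infty$. The inequality $\Delta v^2\ge2|\nabla v|^2$ gives, in the sense of distributions,
\begin{equation}\label{Energy}
H''-nH'\ge2\big(\|V_t\|^2+\|\nabla_{\Sph}V\|^2-\lambda_\ell\|V\|^2\big)\ge cD-C\|V_<\|^2.
\end{equation}

We estimate $V_<$. Let $Y$ be a normalized spherical harmonic of degree $i<\ell$, and let $y(t)=\langle V,Y\rangle$. Since $\langle\mathcal LV,(1-\psi)Y\rangle=0$, we have
$$y''-ny'+(\lambda_\ell-\lambda_i)y=g''-ng'-k,$$
where
$$g=\langle V,\psi Y\rangle,\qquad k=\int_{\Sph}\nabla_{\Sph}V\cdot\nabla_{\Sph}(\psi Y)-\lambda_\ell V\psi Y.$$
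The value of $k$ does not change if $V$ is replaced by $V-V_\ell$. Hence $|g'|+|k|\le C\delta D^{1/2}$.

The characteristic roots are $a=\ell-i$ and $b=\ell+i+d-2$, and $1\le a<b$. So the equation has only one solution that is bounded as $t\to\infty$. With $\mathcal G(s)=(e^{-as}-e^{-bs})/(b-a)$, it is
$$y(t)=-\int_0^\infty\big[(\mathcal G'+n\mathcal G)(s)\,g'(t+s)+\mathcal G(s)\,k(t+s)\big]\,ds.$$
Therefore
\begin{equation}\label{Low}
\|V_<(t)\|^2\le C\delta^2\int_t^\infty e^{t-s}D(s)\,ds.
\end{equation}

Fix $T>1$. Let $\chi_0$ be smooth and non-decreasing, with $\chi_0=0$ for $t\le1/2$ and $\chi_0=1$ for $t\ge1$. Set $\chi=\chi_0\min\{1,e^{(T-t)/2}\}$. Then $\chi(t)\le e^{(s-t)/2}\chi(s)$ for $t\le s$, so \eqref{Low} gives
$$\int\chi\|V_<\|^2\le C\delta^2\int\chi D<\infty.$$
We test \eqref{Energy} with $\chi$. For small $\delta$ we obtain $\int H(\chi''+n\chi')\ge0$. The measure $\chi''+n\chi'$ is non-positive on $(1,\infty)$, and it has an atom of mass $-1/2$ at $T$. Thus $H(T)\le C\int_{1/2}^1H\le C$. The conclusion follows from \eqref{Adm}.
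\end{proof}

\subsection{Lipschitz dependence of the profile}
Fix $0\in\Lambda_m^j(u)$. For the rest of this section, constants may depend on $u$.

The zeros of $p_0$ on $\Eq$ have finite $\mathcal H^{d-3}$ measure, and hence zero capacity in $\Sph$. So there is a smooth $\psi$ that equals $1$ near these zeros and is small enough for Lemma \ref{Linear} with $\ell=m-1$ and $\ell=m$. Take $\tau>0$ such that $p_0>\tau$ on $\Eq\cap\supp(1-\psi)$. By \eqref{Monneau} and \eqref{Adm}, there are $0<r_0\ll r_1$ such that
$$|u(q+x)-p_0(x)|\le\tau|x|^m\quad\text{for $|x|\le r_1$ and $q\in Z:=\Lambda_{\ge m}(u)\cap\overline{B_{r_0}}$.}$$
Thus, for $q\in Z$, the function $u(q+\cdot)$ is harmonic near each $x\in B_{r_1}\setminus\{0\}$ with $\hat x\in\supp(1-\psi)$.

\begin{lem}\label{Lip}
Let $q,\tq\in Z$, $h=\tq-q$ and $|x|\le r_0$. Then
\begin{align}
|u(\tq+x)-u(q+x)|&\le C|h||x|^m,\label{Diff}\\
|\partial_hu(q+x)|&\le C|h||x|^{m-1}(|x|+|h|).\label{Der}
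\end{align}
In particular,
\begin{equation}\label{Profiles}
\|p_{\tq}-p_q\|\le C|h|,\qquad\|\partial_hp_q\|\le C|h|^2.
\end{equation}
\end{lem}

\begin{proof}
The function $v=u(\tq+\cdot)-u(q+\cdot)$ is admissible, bounded by $C|h|$, and $O(|x|^m)$ at $0$. Lemma \ref{Linear} with $\ell=m$ gives \eqref{Diff} in $B_{r_1}$.

Let $e=h/|h|$ and $w=\partial_eu(q+\cdot)$, so that $v=|h|\int_0^1w(\cdot+sh)\,ds$. For $2|h|\le r\le r_1/2$, Caccioppoli's inequality gives
$$\big\|w-v/|h|\big\|_{L^2(B_r)}\le|h|\,\|\nabla w\|_{L^2(B_{3r/2})}\le C\frac{|h|}r\|w\|_{L^2(B_{2r})}.$$
Thus $a(r)=r^{-m-d/2}\|w\|_{L^2(B_r)}$ satisfies $a(r)\le C+C\frac{|h|}ra(2r)$. Iterating downward from $r_1$ gives $a(r)\le C$ as long as $r$ is a large multiple of $|h|$. With a larger constant, this holds for all $r\in[|h|,r_1]$.

By \eqref{Adm}, we obtain \eqref{Der} for $|x|\ge|h|$, and $|w|\le C|h|^m$ in $B_{|h|}$. The Lipschitz bound for $u_{q,r}$ gives $w=O(|x|^{m-1})$. So Lemma \ref{Linear} with $\ell=m-1$, applied in $B_{|h|}$, gives \eqref{Der} for $|x|\le|h|$. We get \eqref{Profiles} by sending $|x|\to0$.
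\end{proof}

After decreasing $r_0$, we have $p_q\ne0$ and $\dim L_q\le j$ on $Z$. Then $S=\Lambda_m^j(u)\cap\overline{B_{r_0}}$ is compact. For $q\in S$, let $\pi_q$ be the orthogonal projection of $\R^{d-1}$ onto $L_q^\perp$. The maps $e\mapsto\partial_ep_q$ have constant rank on $S$. Therefore $\pi_q$ is Lipschitz in $q$, and $\|\partial_ep_q\|\ge c|\pi_qe|$. By \eqref{Profiles},
\begin{equation}\label{Flat}
|\pi_q(\tq-q)|\le C|\tq-q|^2\quad\text{for $q\in S$ and $\tq\in Z$.}
\end{equation}

\subsection{Conservation laws}
For $q\in S$, define
$$\mathcal V_q=\{e\in\R^{d-1}:\ \partial_eu(q+x)=O(|x|^m)\text{ as $x\to0$}\}.$$
This is a subspace of $L_q$. By Lemma \ref{Linear},
\begin{equation}\label{Bundle}
|\partial_eu(q+x)|\le C|e||x|^m\quad\text{for $e\in\mathcal V_q$ and $|x|\le r_0$.}
\end{equation}
Hence $\mathcal V=\{(q,e):q\in S,\ e\in\mathcal V_q\}$ is closed. For $a,b\in\R^{d-1}$, let $X_{ab}=(a\cdot x)\partial_b-(b\cdot x)\partial_a$.

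\begin{lem}\label{Conserve}
There is a function $\Theta$ with $\Theta(0+)=0$ such that the following holds for $q,\tq\in S$, $r\le r_0$, $e\in\R^{d-1}$, $|a|,|b|\le1$ and $X=X_{ab}$:
\begin{align}
|\langle\partial_eu_{q,r},\partial_bu_{q,r}\rangle-\langle\partial_ep_q,\partial_bp_q\rangle|&\le\Theta(r)\sup_{s\le r}\|\partial_eu_{q,s}\|,\label{C1}\\
|\langle u_{\tq,r}-u_{q,r},Xu_{q,r}\rangle-\langle p_{\tq}-p_q,Xp_q\rangle|&\le\Theta(r)|\tq-q|.\label{C2}
\end{align}
Moreover, the limit
\begin{equation}\label{C3}
J_q(e,X)=\lim_{r\to0}\langle r^{-1}\partial_eu_{q,r},Xu_{q,r}\rangle
\end{equation}
exists uniformly on bounded subsets of $\mathcal V$. In particular it is continuous on $\mathcal V$.
\end{lem}

\begin{proof}
We write $\eps_q,\kappa_q,\nu_q$ for the objects of Section 2 centered at $q$. The function $\|u_{q,r}-p_q\|$ is continuous in $q$ and monotone in $r$. By Dini's theorem, it tends to $0$ uniformly on $S$. By the $C^{1,1/2}$ estimate, $u_{q,r}\to p_q$ in $C^1$ on closed half-balls, uniformly in $q$. Since $\eps_q(r)\le C\sqrt r+2\nu_q(B_{\sqrt r})$, \eqref{Mass} shows that $\eps_q(r)\to0$ uniformly as well.

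The function on the left of \eqref{Expansion} is harmonic in $B_1$. The operator $x\cdot\nabla-m$ annihilates $\Pm$, and $\|\nabla U_r\|_{L^1(B_1)}\le C\mu_r(B_2)$. Hence $\|\dot u_{q,r}\|_{L^1(B_{1/2})}\le C\kappa_q(r)$. Since $\dot u_{q,r}$ is admissible, $\|\nabla\dot u_{q,r}\|_{L^2(B_{1/4})}\le C\kappa_q(r)$. Summing over dyadic annuli gives
\begin{equation}\label{Length}
\int_0^r\|\nabla\dot u_{q,s}\|\frac{ds}s\le C\eps_q(r).
\end{equation}
We take $\Theta=C\sup_{q\in S}\eps_q$ with $C$ large.

Suppose that $w_1,w_2$ are continuous, vanish on $\Lambda(u)$, and are harmonic elsewhere. Then $\int\nabla w_1\cdot\nabla(\varphi w_2)=0$ for every cut-off $\varphi$, as one sees by replacing $w_2^\pm$ with $(w_2^\pm-t)^+$ and sending $t\to0$. The same holds with the indices exchanged. Therefore
$$\int_{\partial B_r(q)}w_1\partial_rw_2-w_2\partial_rw_1=0\quad\text{for almost every $r$.}$$
We apply this to $\partial_eu$ paired with $\partial_bu$, and to $\partial_eu$ paired with the rotation $Xu$ about $q$. This gives
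\begin{align*}
r\partial_r\langle\partial_eu_{q,r},\partial_bu_{q,r}\rangle&=2\langle\partial_eu_{q,r},\partial_b\dot u_{q,r}\rangle,\\
r\partial_r\langle r^{-1}\partial_eu_{q,r},Xu_{q,r}\rangle&=2\langle r^{-1}\partial_eu_{q,r},X\dot u_{q,r}\rangle.
\end{align*}
With \eqref{Length} and \eqref{Bundle}, these identities prove \eqref{C1} and \eqref{C3}.

The pair $u$, $Xu$ gives $\langle\dot u_{q,r},Xu_{q,r}\rangle=\langle u_{q,r},X\dot u_{q,r}\rangle$. Since $X$ is antisymmetric on the sphere, both sides vanish. The same is true at $\tq$. Consequently
$$r\partial_r\langle u_{\tq,r}-u_{q,r},Xu_{q,r}\rangle=\langle u_{\tq,r}-u_{q,r},X\dot u_{\tq,r}+X\dot u_{q,r}\rangle.$$
Now \eqref{C2} follows from \eqref{Diff} and \eqref{Length}.
\end{proof}

These quantities determine the second fundamental form of the stratum. For $(q,e)\in\mathcal V$ and $a\in L_q$, define $A_q(e,a)\in L_q^\perp$ by
$$\langle\partial_{A_q(e,a)}p_q,\partial_bp_q\rangle=-NJ_q(e,X_{ab})\quad\text{for all $b\in L_q^\perp$.}$$
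This is bilinear in $(e,a)$, and continuous in $(q,e,a)$.

We say that $f\in\Pm$ \textit{represents} $(q,e)$ if $\langle f,Xp_q\rangle=J_q(e,X)$ for all $X=X_{ab}$. For $a\in L_q$ we have $X_{ab}p_q=(a\cdot x)\partial_bp_q$. The divergence theorem applied to $f\,\partial_bp_q\,a$ in $B_1$ gives $\langle\partial_af,\partial_bp_q\rangle=N\langle f,X_{ab}p_q\rangle$. So if $f$ represents $(q,e)$, then
\begin{equation}\label{Represent}
\langle\partial_af+\partial_{A_q(e,a)}p_q,\partial_bp_q\rangle=0\quad\text{for all $a\in L_q$, $b\in\R^{d-1}$.}
\end{equation}

\begin{lem}\label{SecondOrder}
The form $A_q$ is symmetric on $\mathcal V_q\times\mathcal V_q$. Suppose that $q_n\ne\tq_n$ are points of $S$ converging to $q$. Let $h_n=\tq_n-q_n$, $\rho_n=|h_n|$, and assume $e_n=h_n/\rho_n\to e$. Then $e\in\mathcal V_q$ and
$$\rho_n^{-2}\pi_{q_n}h_n\to\tfrac12A_q(e,e).$$
If also $a_n\in L_{\tq_n}$ and $a_n\to a$, then $\rho_n^{-1}\pi_{q_n}a_n\to A_q(e,a)$.
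\end{lem}

\begin{proof}
We use the following observation twice. Suppose $q_n\to q$ in $S$ and $r_n\to0$. The contact sets of $u_{q_n,r_n}$ accumulate only on $\{p_q=0\}'$, which has zero capacity. So a locally bounded sequence of multiples of tangential derivatives of $u_{q_n,r_n}$ has a subsequence converging to an entire harmonic function. By \eqref{Adm}, the convergence is weak in $H^1_{loc}$, and hence strong in $L^2(\Sph)$.

For $e,\bar e\in\mathcal V_q$, take limits $f,\bar f$ of $r^{-1}\partial_eu_{q,r}$ and $r^{-1}\partial_{\bar e}u_{q,r}$ along a common sequence. By \eqref{Bundle} they belong to $\Pm$. They represent $(q,e)$ and $(q,\bar e)$, and $\partial_{\bar e}f=\partial_e\bar f$. Now \eqref{Represent} gives the symmetry.

Consider the sequences in the statement. Passing to the limit in \eqref{Der} gives $e\in\mathcal V_q$. The quotients in question are bounded, so it suffices to identify their limits along subsequences. By \eqref{Profiles} we may assume
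$$\rho_n^{-1}(p_{\tq_n}-p_{q_n})\to f\in\Pm.$$
Divide \eqref{C2} by $\rho_n$, send $n\to\infty$, and then send $r\to0$. This shows that $f$ represents $(q,e)$.

Since $\partial_{a_n}p_{\tq_n}=0$, we have
$$\partial_{a_n}(p_{\tq_n}-p_{q_n})+\partial_{\pi_{q_n}a_n}p_{q_n}=0.$$
Thus any limit $\dot a\in L_q^\perp$ of $\rho_n^{-1}\pi_{q_n}a_n$ satisfies $\partial_af+\partial_{\dot a}p_q=0$. By \eqref{Represent}, $\dot a=A_q(e,a)$.

For the remaining limit, set
$$w_n=\rho_n^{-1}\partial_{e_n}u_{q_n,\rho_n},\qquad v_n=\rho_n^{-1}(u_{\tq_n,\rho_n}-u_{q_n,\rho_n})=\int_0^1w_n(\cdot+se_n)\,ds.$$
By Lemma \ref{Lip}, $|w_n|\le C|x|^{m-1}(1+|x|)$ and $|v_n|\le C|x|^m$ in $B_{r_0/\rho_n}$. Along a subsequence, $w_n$ converges to $g_m+g_{m-1}$, where $g_i$ is an $i$-homogeneous harmonic polynomial. Then $v_n$ converges to $\int_0^1(g_m+g_{m-1})(\cdot+se)\,ds$, which must vanish to order $m$ at $0$. Hence
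$$v_n\to g_m,\qquad g_{m-1}=-\tfrac12\partial_eg_m.$$
By \eqref{C2} with $r=\rho_n$, we have $\langle g_m,Xp_q\rangle=\langle f,Xp_q\rangle$. So $g_m$ represents $(q,e)$.

By \eqref{Der}, $\|\partial_{e_n}u_{q_n,s}\|\le C\rho_n$ for $s\le\rho_n$. We divide \eqref{C1} at $r=\rho_n$ by $\rho_n$, and then use \eqref{Represent}:
$$\langle\rho_n^{-2}\partial_{h_n}p_{q_n},\partial_bp_{q_n}\rangle\to\langle g_{m-1},\partial_bp_q\rangle=\tfrac12\langle\partial_{A_q(e,e)}p_q,\partial_bp_q\rangle.$$
Since $\partial_{h_n}p_{q_n}=\partial_{\pi_{q_n}h_n}p_{q_n}$ and $b$ is arbitrary, the proof is complete.
\end{proof}

\section{Optimal rates and stratification}

\begin{proof}[Proof of Theorem \ref{MainRate}]
By \eqref{ByEps}, it suffices to show $\eps=O(\omega)$. For odd $m$ this is Lemma \ref{OddMain}. If $m=2$ and $j=0$, then $p>0$ on $\Eq$, and the last statement of Lemma \ref{EvenMain} applies.

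In case (ii), every alternative in Lemma \ref{EvenMain} gives $r\eps'\ge c\eps/|\log\eps|$ for small $r$, with $c$ universal. Hence $|\log\eps(r)|^2\ge2c|\log r|-C$.

In the other cases, every alternative gives $r\eps'\ge c\eps^{1+\beta}$ for small $r$, where $c$ may depend on $p$. In case (iii) we have $\beta=(d-j-2)/m$, since alternative c) is either absent or involves $\Psi_2$. In case (iv) we have $\beta=(d-j-3)/2$, which is at least $(d-j-2)/m$. Integrating gives $\eps(r)\le C|\log r|^{-1/\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainSharp}]
The last paragraph of the theorem follows from Lemma \ref{EvenMain} and Lemma \ref{Slow}. For the examples, write $y=(x_1,\dots,x_{d-1-j})$.

For odd $m$, take the harmonic polynomial with zero trace and $\partial_du=-(1+x_1)|y|^{m-1}$ on $\HPP$, and reflect it evenly. For $m=2$ and $j=0$, take the even harmonic polynomial with trace $(1+x_1)|x'|^2$. Both are solutions in $B_1$ with a non-zero term of degree $m+1$. This settles case (i).

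For even $m$ and $j\ge1$, let $p\in\Pm^+$ have trace $|y|^m$. Its spine has dimension $j$, and $\gamma_p(s)\le C\Psi_{d-j}(s^{1/m})$. Lemma \ref{Slow} gives case (iii), and case (ii) with $j=d-2$.

For even $m\ge4$ and $j=0$, let $p$ have trace $|x'|^{m-2}(|x'|^2-x_1^2)$. Its spine is trivial, and $\gamma_p(s)\le C\Psi_{d-1}(Cs^{1/2})$. Lemma \ref{Slow} gives the rest of case (ii), and case (iv) with $j=0$. For case (iv) with $j\ge1$, take this example in dimension $d-j$, and extend it as a constant in $j$ further variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainStrat}]
We work near $0\in\Lambda_m^j(u)$.

\textit{Odd $m$.} By Lemma \ref{OddHolder} and \eqref{ByEps}, $u_{q,r}\to p_q$ uniformly for $q\in\Lambda_{\ge m}(u)$ near $0$. So $p_q$ is continuous in $q$, and bounded away from zero near $0$. Thus Lemma \ref{OddMain} holds with uniform constants on a compact neighborhood $Z$ of $0$ in $\Lambda_m(u)$. It gives polynomials $T_q$ that approximate $u$ at $q\in Z$.

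We apply \eqref{Second} at $q$ and at $\tq$, on half-balls of radius comparable to $|\tq-q|$. By the equivalence of norms on polynomials,
$$|D^i(T_{\tq}-T_q)(q)|\le C|\tq-q|^{m+1+\frac1m-i}\quad\text{for $0\le i\le m+1$.}$$
Whitney's extension theorem \cite{Wh,St} gives $F\in C^{m+1,1/m}(\R^d)$ with Taylor polynomial $T_q$ at each $q\in Z$. In particular $p_q$, which is determined by $D^mF(q)$, is Lipschitz in $q$. The map $x'\mapsto D^{m-1}F(x',0)$ is of class $C^{2,1/m}$ and vanishes on $Z$. Its differential at $0$ has kernel $L_0$. We apply the implicit function theorem to $d-1-j$ of its components with independent differentials. This gives the manifold, which is a point if $j=0$.

\textit{Even $m$.} The Lipschitz estimate is \eqref{Profiles}. If $j=0$, then \eqref{Flat} shows that $0$ is isolated. Let $j\ge1$, and split $\R^{d-1}=L_0\times L_0^\perp$. By \eqref{Flat}, after decreasing $r_0$, the set $S$ is the graph of a Lipschitz function $f$ over a compact set $S_0\subset L_0$. For $z\in S_0$ and $q=(z,f(z))$, the spine $L_q$ is the graph of a linear map $T_z$, which is continuous in $z$.

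Write $\hat a=(a,T_za)$ for $a\in L_0$, and let $\Sigma_z(a,b)=b-T_za$. Then $\Sigma_z=\Sigma_z\pi_q$. Define
$$\mathcal W_z=\{e\in L_0:\hat e\in\mathcal V_q\},\qquad B_z(e,a)=\Sigma_zA_q(\hat e,\hat a)\quad\text{for $e\in\mathcal W_z$, $a\in L_0$.}$$
Suppose that $z_n\ne\tilde z_n$ converge to $z$ in $S_0$, and that $k_n=\tilde z_n-z_n$ satisfies $k_n/|k_n|\to e$. By Lemma \ref{SecondOrder}, $e\in\mathcal W_z$ and
\begin{equation}\label{Jets}
\frac{f(\tilde z_n)-f(z_n)-T_{z_n}k_n}{|k_n|^2}\to\frac12B_z(e,e),\qquad\frac{T_{\tilde z_n}-T_{z_n}}{|k_n|}\to B_z(e,\cdot).
\end{equation}

It remains to extend $B_z$ to all directions. Let $\Pi$ be the orthogonal projection of $L_0$ onto $\mathcal W_z$. Any bilinear map $B$ on $\mathcal W_z\times L_0$ that is symmetric on $\mathcal W_z\times\mathcal W_z$ has the symmetric extension
$$(e,a)\mapsto B(\Pi e,a)+B(\Pi a,e)-B(\Pi e,\Pi a),$$
whose norm is at most $3|B|$. So the set $\mathcal F(z)$ of symmetric extensions of $B_z$ to $L_0\times L_0$ is a non-empty affine space.

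Let $B\in\mathcal F(z)$ and $z_n\to z$. Since $\mathcal V$ is closed and $A$ is continuous, the norm of $B_{z_n}-B$ on $\mathcal W_{z_n}\times L_0$ tends to $0$. Extending this difference as above gives elements of $\mathcal F(z_n)$ that converge to $B$. Thus $\mathcal F$ is lower semicontinuous. By Michael's theorem \cite{Mi}, a lower semicontinuous map from a metric space to the non-empty closed convex subsets of a Euclidean space has a continuous selection. Let $\bar B_z\in\mathcal F(z)$ be one.

By \eqref{Jets} and compactness, uniformly for $z,\tilde z\in S_0$ as $k=\tilde z-z\to0$,
$$f(\tilde z)=f(z)+T_zk+\tfrac12\bar B_z(k,k)+o(|k|^2),\qquad T_{\tilde z}=T_z+\bar B_z(k,\cdot)+o(|k|).$$
These are Whitney's conditions of order two for $(f,T,\bar B)$. Hence $f$ extends to a $C^2$ function on $L_0$ by \cite{Wh}, and the graph of the extension contains $S$.
\end{proof}

\end{document}
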